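\documentclass[12pt]{amsart}
\usepackage[a4paper, left=28mm, right=28mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\OO{{\mathcal O}}
\def\PP{{\mathbb P}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Symmetric determinantal representations of real plane curves]
{Symmetric determinantal representations of real plane curves and their index functions}
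\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which real ternary forms of degree $n$ are determinants of real symmetric
$n\times n$ matrices of linear forms, and which signatures these matrices can have.
No smoothness, reducedness or genericity is assumed.
A real plane curve has such a representation if and only if it has a real point
or its degree is divisible by four.
When this condition holds, every function satisfying three elementary necessary conditions
is the index function of a representation.
The definite case is the theorem of Helton and Vinnikov which settled the Lax conjecture.
The proof constructs non-effective real theta characteristics on nodal curves
from maximal isotropic subgroups of $2$-torsion points.
\end{abstract}

\maketitle

\section{Introduction}

Let $C\subset\PP^2_K$ be the plane curve defined by a non-zero form $F$ of degree $n\geq1$ over a field $K$.
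A \emph{net of size $n$} is an $n\times n$ matrix of linear forms
\[ M=x_0M_0+x_1M_1+x_2M_2 . \]
A \emph{symmetric determinantal representation} of $C$ over $K$ is a symmetric net of size $n$
over $K$ whose determinant is a non-zero multiple of $F$.
Over $\C$ one always exists.
Over global fields its existence cannot even be tested locally, as Ishitsuka and Ito showed in \cite{II}.
Here we solve the problem over $\R$ for all plane curves,
and we find all the signatures that the representations can have.

Our first result is the real counterpart of Dixon's theorem.

\begin{thm}[see Subsection \ref{Sub:Existence}]
\label{Thm:Dixon}
Let $C\subset\PP^2_\R$ be a plane curve of degree $n$, possibly singular, reducible or non-reduced.
Then $C$ has a symmetric determinantal representation over $\R$ if and only if
$C(\R)\neq\emptyset$ or $4\mid n$.
\end{thm}

It is a consequence of a more precise statement.
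Let $S:=(\R^3\setminus\{0\})/\R_{>0}$ be the sphere of rays, and let $Z\subset S$ be the zero set of $F$.
The connected components of $S\setminus Z$ are the \emph{chambers}.
A point $p\in Z$ is a \emph{wall point} if the reduced curve $C_{\mathrm{red}}$ is smooth at $p$.
Exactly one irreducible factor of $F$ vanishes at such a point,
and its exponent in $F$ is the \emph{multiplicity} $m(p)$.
For a Hermitian matrix $T$, let $\ind T$ be the number of its negative eigenvalues.

\begin{defn}
\label{Def:Index}
An \emph{index function} for $F$ is a locally constant function $\iota\colon S\setminus Z\to\Z$ such that
\begin{enumerate}
\item[(a)] $(-1)^{\iota(x)}F(x)>0$ for all $x$,
\item[(b)] $\iota(x)+\iota(-x)=n$ for all $x$, and
\item[(c)] at each wall point $p$, the values of $\iota$ on the two sides of $Z$ differ by at most $m(p)$.
\end{enumerate}
We call $F$ \emph{exceptional} if $n\equiv2\pmod4$ and $Z=\emptyset$.
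\end{defn}

\begin{thm}[see Section \ref{Sec:Main}]
\label{Thm:Main}
Let $F$ be a non-zero real ternary form of degree $n\geq1$, and let $\iota\colon S\setminus Z\to\Z$ be a function.
\begin{enumerate}
\item There is a real symmetric net $M$ of size $n$ with $\det M=F$ and $\ind M=\iota$ on $S\setminus Z$
if and only if $\iota$ is an index function for $F$ and $F$ is not exceptional.
\item There is a Hermitian net with these properties if and only if $\iota$ is an index function for $F$.
\end{enumerate}
\end{thm}

In particular, every Hermitian net with non-zero, non-exceptional determinant
shares its determinant and its index function with a real symmetric net.

The signatures that occur at one given point are governed by topology alone.
For $x,y\in S\setminus Z$, consider piecewise smooth paths from $x$ to $y$ which meet $Z$ only at finitely many wall points, transversally.
Let $d(x,y)$ be the least number of crossings of such a path, counted with multiplicity.

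\begin{cor}[see Subsection \ref{Sub:Signature}]
\label{Cor:Signature}
Assume that $F$ is the determinant of some real symmetric net, and let $e\in S\setminus Z$ and $q\in\Z$.
There is a real symmetric net $M$ with $\det M=F$ and $\ind M(e)=q$ if and only if
\[ (-1)^qF(e)>0\qquad\text{and}\qquad|n-2q|\leq d(e,-e). \]
\end{cor}

If $C$ is smooth and $e$ lies inside exactly $k$ ovals,
then $d(e,-e)$ is $2k$ for even $n$ and $2k+1$ for odd $n$.

\begin{rem}
Theorem \ref{Thm:Main} contains the theorem of Helton and Vinnikov \cite{HV},
from which Lewis, Parrilo and Ramana deduced the Lax conjecture \cite{LPR}.
Indeed, suppose that $F(e)>0$ and that $\lambda\mapsto F(\lambda e-x)$ has only real roots for every $x\in\R^3$.
Let $\iota(x)$ be the number of negative roots.
Conditions (a) and (b) are clear.
It is enough to check (c) at a general wall point $p$, where exactly $m(p)$ of the roots vanish.
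Since $\iota(e)=0$, we obtain a representation which is positive definite at $e$.
\end{rem}

\begin{rem}
Helton, McCullough and Vinnikov proved that every real polynomial is the determinant of a
symmetric matrix of affine linear forms, of some size \cite[\S14]{HMV}.
For polynomials of degree $n$ in two variables, we find the least size exactly.
It is $n$ or $n+1$ (Corollary \ref{Cor:Affine}).
\end{rem}

\begin{rem}
For a plane curve over a number field, Theorem \ref{Thm:Dixon} decides
the local condition of \cite{II} at every real place.
It says nothing about the finite places, nor about the global problems raised there.
(For a counterexample to the local-global principle over the rationals, see \cite{IIOTU}.)
Proposition \ref{Prop:Fields} shows that the existence of non-effective theta characteristics
is special to real closed and separably closed fields.
\end{rem}

The subject begins with Dixon's treatment of general complex curves \cite{Dixon},
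which was completed to all complex plane curves in \cite[Remark 4.4]{Beauville}.
For a smooth curve, representations correspond to non-effective theta characteristics (see \cite[Theorem 2.2]{II}).
Gross and Harris counted the even and the odd real theta characteristics \cite{GH}.
This is enough for smooth quartics, on which even implies non-effective (see \cite{PSV}), but not in higher degree.
Vinnikov classified the Hermitian representations of smooth real curves and studied their signatures \cite{Vinnikov}.
His work led to the definite real symmetric representations of \cite{HV},
for which Hanselka later gave an algebraic proof \cite{Hanselka}.
The result closest to Theorem \ref{Thm:Main} is due to Degtyarev, Itenberg and Kharlamov \cite[\S3.5]{DIK}.
For a smooth curve with real points, they translate index functions into orientations of the real locus,
and they realize a given orientation by a real symmetric net \emph{after a small perturbation of the curve}.
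One orientation is excluded when $n\equiv\pm1\pmod 8$.
One cannot simply let the perturbation tend to zero, because the theta characteristic may become effective in the limit.
Theorem \ref{Thm:Main} requires no perturbation, includes the excluded orientation,
and allows arbitrary singularities, multiple components and an empty real locus.

The proof goes as follows.
An index function orients the real locus of the normalization of $C$, except at finitely many sources and sinks.
We glue sources to sinks, and we add a few more nodes to deal with the components of even genus without real points.
On the resulting nodal curve we look for a non-effective real theta characteristic inducing the orientation.
We cannot name one in advance.
However, the admissible twists include a maximal isotropic subgroup of $2$-torsion points,
and a theta divisor contains no translate of such a subgroup.
After twisting, a determinant argument selects suitable identifications at the nodes.
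The matrix and its signature are then read off from a trace form.

Section \ref{Sec:Index} proves the necessity of the conditions and constructs the orientation.
Section \ref{Sec:Theta} contains the lemma on theta divisors, which is applied to real curves in Section \ref{Sec:Real}.
The nodes are introduced in Section \ref{Sec:Nodes}, and Theorem \ref{Thm:Main} is proved in Section \ref{Sec:Main}.
The other statements are deduced in Section \ref{Sec:Applications}.

\subsection*{Notation}

Let $Y$ be a smooth projective curve over $\R$, not necessarily connected.
A \emph{component} of $Y$ is a connected component of the scheme $Y$.
Its complex points form one or two Riemann surfaces, and only one if it has a real point.
Divisors, meromorphic functions and meromorphic differentials are taken on $Y(\C)$.
A bar denotes complex conjugation, so that $\bar w(P)=\overline{w(\bar P)}$, and \emph{real} means fixed by it.
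Finite sets are identified with reduced divisors, and $L(D):=\{w\mid\dv w+D\geq0\}$.
We use two standard facts.
A real principal divisor is the divisor of a real function.
If $Y$ is connected and $Y(\R)\neq\emptyset$, every divisor class fixed by conjugation contains a real divisor
(see \cite[\S3]{II}).

\section{Index functions and orientations}
\label{Sec:Index}

\subsection{Necessary conditions}

\begin{prop}
\label{Prop:Necessary}
If $M$ is a Hermitian net with $\det M=F\neq0$, then $\ind M$ is an index function for $F$.
If $M$ is real, then $F$ is not exceptional.
\end{prop}

\begin{proof}
Conditions (a) and (b) are clear.
At a wall point $p$, the corank of $M(p)$ is at most the order of vanishing of $\det M$, which is $m(p)$.
Near $p$, the index lies between $\ind M(p)$ and $\ind M(p)$ plus this corank. This gives (c).

If $M$ is real and $Z=\emptyset$, then $M$ identifies the sum of $n$ tautological line bundles on $\PP^2(\R)$
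with a trivial bundle.
Taking Stiefel--Whitney classes, we get $(1+a)^n=1$ in $\F_2[a]/(a^3)$. Hence $4\mid n$ (cf.\ \cite{ALP}).
\end{proof}

\subsection{The oriented normalization}
\label{Sub:Orientation}

Write $F$ as a product of irreducible real forms $G_1\cdots G_k$, with repetitions.
Let $Y_j$ be the normalization of the curve $C_j=\{G_j=0\}$, and let
\[ \varphi\colon Y:=Y_1\sqcup\dots\sqcup Y_k\longrightarrow\PP^2_\R \]
be the natural map.
An \emph{arc} is a connected component of the set of smooth real points of $C_{\mathrm{red}}$.
An arc of multiplicity $m$ has exactly $m$ lifts to $Y(\R)$,
and the lifts of all the arcs cover $Y(\R)$ up to a finite set.

Fix an orientation of $S$ and an index function $\iota$.
For an oriented arc $a$, choose a point of $S$ above it and put
\[ j(a):=\iota(\text{right side of }a)-\iota(\text{left side of }a). \]
The antipodal map interchanges left and right and replaces $\iota$ by $n-\iota$, so $j(a)$ is well defined.
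By (a) and (c) we have $j(a)\equiv m\pmod2$ and $|j(a)|\leq m$.
We orient $(m+j(a))/2$ of the lifts of $a$ in the direction of $a$, and the others in the opposite direction.
Doing this once for each arc, we orient $Y(\R)$ outside a finite set.

A point of $Y(\R)$ is a \emph{source} (resp.\ a \emph{sink}) if the orientation points away from it
(resp.\ towards it) on both sides. The orientation extends across all other points.

\begin{lem}
\label{Lem:Balance}
Each component of $Y$, and each fiber of $\varphi$, contains as many sources as sinks.
\end{lem}

\begin{proof}
Sources and sinks alternate on every circle of $Y(\R)$, which proves the first assertion.
For the second, let $p\in C(\R)$, and orient the half-branches of $C(\R)$ at $p$ away from $p$.
The total change of $\iota$ along a small circle around a point of $S$ above $p$ is zero.
Hence the sum of $j$ over the half-branches is zero.
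The lifts of the half-branches are the two sides of each real point $P\in\varphi^{-1}(p)$.
By construction, $P$ contributes $2$ to the sum if it is a source, $-2$ if it is a sink, and $0$ otherwise.
\end{proof}

\section{Theta divisors and maximal isotropic subgroups}
\label{Sec:Theta}

The next lemma is classical in substance.
Cosets of maximal isotropic subgroups are used to find $2$-torsion points outside a theta divisor
in \cite[proof of Theorem 1.1]{MP}.
We give a proof of the version we need.

\begin{lem}
\label{Lem:Isotropic}
Let $(A,\Theta)$ be a principally polarized abelian variety over an algebraically closed field
of characteristic different from two.
Let $H\subset A[2]$ be a maximal isotropic subgroup for the Weil pairing.
Then no translate of $H$ is contained in $\Theta$.
\end{lem}

\begin{proof}
Let $\pi\colon A\to A':=A/H$ be the quotient, and let $\psi\colon A'\to A$ be the isogeny with $\psi\pi=[2]$.
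Since $H$ is maximal isotropic, $\OO_A(2\Theta)$ descends to a line bundle $\mathcal M$
which defines a principal polarization of $A'$ \cite[\S23]{MumfordAV}.
Both $\pi^*\psi^*\OO_A(\Theta)$ and $\pi^*\mathcal M^{\otimes2}$ are algebraically equivalent to $\OO_A(4\Theta)$.
Therefore $\mathcal N:=\psi^*\OO_A(\Theta)$ is a translate of $\mathcal M^{\otimes2}$.
It is base point free, and its theta group is an extension of $A'[2]$ acting irreducibly on
$H^0(A',\mathcal N)$ \cite[\S1, Theorem 2]{MumfordEq}.
So the translates of the divisor $\psi^*\Theta$ by $A'[2]$ span the linear system $|\mathcal N|$,
and they have no common point.

Given $a\in A$, write $a=\psi(a')$.
There is $b\in A'[2]$ with $a+\psi(b)\notin\Theta$.
If $b=\pi(c)$, then $\pi(2c)=0$, and so $\psi(b)=2c\in H$.
\end{proof}

Now let $Y$ be a smooth projective curve over $\R$.
The group $J$ of divisor classes of degree zero on each connected component of $Y(\C)$
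is the torus $(\Lambda\otimes\R)/\Lambda$, where $\Lambda:=H_1(Y(\C),\Z)$.
Conjugation acts on it through its action on $\Lambda$, which reverses the sign of the intersection form.
Hence the eigenlattices $\Lambda^{\pm}\subset\Lambda$ for the eigenvalues $\pm1$ are isotropic.
They are primitive, and their ranks add up to the rank of $\Lambda$.
It follows that
\[ H^{\pm}:=\tfrac12\Lambda^{\pm}/\Lambda^{\pm}\subset J[2] \]
are maximal isotropic subgroups.
Each element of $H^{\pm}$ is of the form $2\gamma$, where $\gamma\in J$ and $\bar\gamma=\pm\gamma$.

\begin{cor}
\label{Cor:Twist}
Let $E$ be a divisor whose degree on each connected component of $Y(\C)$ is the genus of that component minus one.
For each choice of sign, there is $\xi\in H^{\pm}$ such that $L(E+\Delta)=0$ for the divisors $\Delta$ of class $\xi$.
\end{cor}

\begin{proof}
By Riemann's theorem, the classes $[\Delta]\in J$ with $L(E+\Delta)\neq0$ form a theta divisor
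for the product of the canonical principal polarizations. Apply Lemma \ref{Lem:Isotropic}.
\end{proof}

\section{Non-effective theta characteristics on real curves}
\label{Sec:Real}

A real differential $\eta$ on $Y$, non-zero on each component, orients $Y(\R)$ away from its zeros and poles:
the positive tangent vectors are those on which $\eta>0$.
The sources and sinks of this orientation are the real points where $\eta$ has odd order.

\begin{prop}
\label{Prop:Root}
Let $Y$ be a connected smooth projective curve over $\R$.
Let $N=N^+\sqcup N^-$ be a finite subset of $Y(\C)$, stable under conjugation,
such that each connected component of $Y(\C)$ contains equally many points of $N^+$ and of $N^-$.
Assume one of the following.
\begin{enumerate}
\item[(i)] $Y(\R)$ is non-empty and oriented outside a finite set,
and the real points of $N$ are exactly the sources and the sinks.
\item[(ii)] $Y(\R)=\emptyset$ and $\#N/2\equiv\chi(\OO_Y)\pmod 2$.
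\end{enumerate}
Then there are a real differential $\eta\neq0$ and a real divisor $D$ with
\[ \dv\eta+N=2D,\qquad L(D-N^-)=0, \]
such that, in case (i), $\eta$ induces the given orientation.
\end{prop}

\begin{proof}
We first satisfy all the conditions except the vanishing.

In case (i), any non-zero real differential induces the given orientation up to a sign
which changes at finitely many points, evenly many on each circle.
This sign is, outside a finite set, the sign of a real rational function.
To see this, take a smooth function on $Y(\R)$ with that sign and with only simple zeros.
Approximate it in the $C^1$ norm by a regular function on an affine open set containing $Y(\R)$,
and restore the zeros by a small interpolation.
Thus some real differential $\eta_0$ induces the given orientation.
The divisor $\dv\eta_0+N$ has even coefficients at all real points,
so it equals $2D_0+E+\bar E$ with $D_0$ real.
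Choose $P_0\in Y(\R)$. Since $J$ is divisible, we can write
\[ E-(\deg E)P_0=2E'+\dv h . \]
The function $h\bar h$ is non-negative on $Y(\R)$, so we may take
\[ \eta:=\eta_0/(h\bar h),\qquad D:=D_0+(\deg E)P_0+E'+\bar E' . \]

In case (ii), let $\eta_0$ be any non-zero real differential.
Write $\dv\eta_0+N=E+\bar E$, with $E$ supported on one connected component of $Y(\C)$.
The degree of $E$ is $\#N/2-\chi(\OO_Y)$, which is even.
Hence $E=2E'+\dv h$, and we take $\eta:=\eta_0/(h\bar h)$ and $D:=E'+\bar E'$.

In both cases, Corollary \ref{Cor:Twist} applies to $D-N^-$.
Suppose that $\Delta$ is a real divisor and $2\Delta=\dv f$, where $f$ is real and non-negative on $Y(\R)$.
Then $(\eta,D)$ may be replaced by $(f\eta,D+\Delta)$.
So it is enough to show that every class in $H^-$ in case (i), and every class in $H^+$ in case (ii),
contains such a $\Delta$.
Write the class as $2\gamma$ with $\bar\gamma=\mp\gamma$ respectively, and let $\Gamma$ be a divisor of class $\gamma$.

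In case (ii), take $\Delta:=\Gamma+\bar\Gamma$. There is no sign condition.
In case (i), the class $2\gamma$ has order at most two, so it is fixed by conjugation and contains a real divisor $\Delta$.
We have $\Delta-2\Gamma=\dv h_1$, and $\Gamma+\bar\Gamma=\dv h_2$ with $h_2$ real.
Then $2\Delta=\dv(h_1\bar h_1h_2^2)$, and this function is non-negative on $Y(\R)$.
\end{proof}

The case $N=\emptyset$ is worth stating separately.

\begin{cor}
Let $Y$ be a smooth projective geometrically connected curve over $\R$.
If $Y(\R)\neq\emptyset$, every orientation of $Y(\R)$ is induced by a non-effective theta characteristic defined over $\R$.
If $Y(\R)=\emptyset$ and the genus is odd, $Y$ has a non-effective theta characteristic defined over $\R$.
\end{cor}

\section{Theta characteristics on nodal models}
\label{Sec:Nodes}

In this section, $F$ is not exceptional and $\iota$ is an index function for $F$.
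We use the map $\varphi\colon Y\to\PP^2_\R$ and the orientation of Subsection \ref{Sub:Orientation}.

\subsection{The choice of nodes}

We call a component $Y_j$ \emph{obstructed} if $Y_j(\R)=\emptyset$ and $\chi(\OO_{Y_j})$ is odd.
Such a component is geometrically connected of even genus, and it has no theta characteristic over $\R$.

\begin{lem}
\label{Lem:Nodes}
There is a finite set $N\subset Y(\C)$, stable under conjugation and partitioned into ordered pairs
$(P,Q)$ with $\varphi(P)=\varphi(Q)$, with the following properties.
\begin{enumerate}
\item Let $N^+$ (resp.\ $N^-$) be the set of first (resp.\ second) entries of the pairs.
The hypotheses of Proposition \ref{Prop:Root} hold on every component of $Y$.
\item The pairs are divided into three types.
\begin{enumerate}
\item[(I)] Pairs $(P,Q)$ in which $P$ is a source and $Q$ is a sink.
\item[(II)] Pairs $(P,\bar P)$ with $P$ non-real.
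\item[(III)] Couples of pairs $(P,Q)$, $(\bar Q,\bar P)$ with $P$ and $Q$ non-real,
where $Q$ lies on an obstructed component which meets $N$ exactly in $\{Q,\bar Q\}$.
We call it the \emph{distinguished component} of the couple.
\end{enumerate}
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{Lem:Balance}, the sources and the sinks can be arranged in pairs of type (I),
and each component contains equally many of each.

Any two plane curves meet.
So two obstructed components contain points $P$ and $Q$, one on each, with $\varphi(P)=\varphi(Q)$.
These points are non-real, and the couple $(P,Q),(\bar Q,\bar P)$ gives (1) on both components.
This finishes the proof if the number of obstructed components is even.

That number is even when $C(\R)=\emptyset$.
Indeed, each $C_j$ then has even degree $n_j$, and its singular points come in conjugate pairs. Hence
\[ \chi(\OO_{Y_j})\equiv\chi(\OO_{C_j})=n_j(3-n_j)/2\equiv n_j/2\pmod2 . \]
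So the number of obstructed components is congruent to $n/2$, which is even because $F$ is not exceptional.

It remains to treat one obstructed component, of our choice, when $C(\R)\neq\emptyset$.
The others are joined two by two as above.
If some obstructed component contains a point $P$ with $\varphi(P)$ real,
we choose that component and add the pair $(P,\bar P)$.

Otherwise, choose any obstructed component, say $Y_1$.
Some component $Y_2$ contains a point $R$ with $\varphi(R)$ real, and $Y_2$ is not obstructed.
Take $Q\in Y_1(\C)$ and $P\in Y_2(\C)$ with $\varphi(P)=\varphi(Q)$.
This common image is not real, so $P$ is non-real and different from $R$ and $\bar R$.
Add the couple $(P,Q),(\bar Q,\bar P)$.
If $Y_2(\R)\neq\emptyset$, we are done.
If $Y_2(\R)=\emptyset$, we may assume, after replacing $R$ by $\bar R$,
that $R$ and $P$ lie on the same connected component of $Y_2(\C)$.
Add the pair $(\bar R,R)$.
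Then $P,\bar R\in N^+$ and $R,\bar P\in N^-$.
Since $\chi(\OO_{Y_2})$ is even, (1) holds on $Y_2$.
\end{proof}

\subsection{Gluing}

Apply Proposition \ref{Prop:Root} to each component of $Y$.
We obtain a real divisor $D$ and a real differential $\eta_0$ inducing the orientation, with
\begin{equation}
\label{Eq:Root}
\dv\eta_0+N=2D,\qquad L(D-N^-)=0,\qquad\chi(\OO(D-N^-))=0 .
\end{equation}
For $P\in N$, there is a non-zero linear form $\ell_P$ on the fiber of $\OO(D)$ at $P$, unique up to sign, such that
\[ \Res_P(ww'\eta_0)=\ell_P(w)\,\ell_P(w') \]
for local sections $w,w'$ of $\OO(D)$.
For real $w$, the residue of $w^2\eta_0$ is $\geq0$ at a source and $\leq0$ at a sink.
Therefore, choosing the signs suitably at the non-real points, we have
\begin{equation}
\label{Eq:Conj}
\ell_{\bar P}(\bar w)=
\begin{cases}
-\overline{\ell_P(w)}&\text{if $P$ is a sink},\\
\phantom{-}\overline{\ell_P(w)}&\text{otherwise}.
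\end{cases}
\end{equation}

To each pair of type (I) or (II) we assign a parameter $\zeta\in\{\pm i\}$.
To each couple of type (III) we assign one parameter $\zeta\in\{\pm1,\pm i\}$, shared by its two pairs.
The \emph{gluing conditions} are
\begin{equation}
\label{Eq:Glue}
\ell_Q(w)=\zeta\,\ell_P(w)\qquad\text{for every pair }(P,Q).
\end{equation}
Let $\eta$ be obtained from $\eta_0$ by multiplying it by $-\zeta^2=\pm1$ on the distinguished component of each couple.
These components have no real points.
So $\eta$ is real, and it has the same divisor and induces the same orientation as $\eta_0$.

The next proposition says that the gluing conditions define a non-effective real theta characteristic
on the nodal curve obtained by identifying the two points of each pair.
The choice of a sign at each node is familiar from \cite{Harris}.
The point here is that enough of the choices are real.

\begin{prop}
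\label{Prop:Glue}
Let $w,w'$ be meromorphic functions on $Y(\C)$ which are sections of $\OO(D)$ near $N$ and satisfy (\ref{Eq:Glue}).
\begin{enumerate}
\item The function $\bar w$ also satisfies (\ref{Eq:Glue}).
\item We have $\Res_P(ww'\eta)+\Res_Q(ww'\eta)=0$ for every pair $(P,Q)$.
\end{enumerate}
Moreover, the parameters can be chosen so that no non-zero element of $L(D)$ satisfies (\ref{Eq:Glue}).
\end{prop}

\begin{proof}
(1) We conjugate the equation $\ell_Q(w)=\zeta\ell_P(w)$ and use (\ref{Eq:Conj}).
In type (I) we get $\ell_Q(\bar w)=-\bar\zeta\ell_P(\bar w)=\zeta\ell_P(\bar w)$.
In the other types we get $\ell_{\bar P}(\bar w)=\zeta\ell_{\bar Q}(\bar w)$.
This is the condition on $\bar w$ for the pair $(\bar Q,\bar P)$,
which is the same pair in type (II), and the other pair of the couple in type (III).

(2) In types (I) and (II), the sum is $(1+\zeta^2)\ell_P(w)\ell_P(w')=0$.
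For a couple $(P,Q),(\bar Q,\bar P)$, we have $\eta=-\zeta^2\eta_0$ near $Q$ and $\bar Q$,
and $\eta=\eta_0$ near $P$ and $\bar P$.
The two sums are
\[ (1-\zeta^4)\,\ell_P(w)\ell_P(w')=0,\qquad(-\zeta^2+\zeta^2)\,\ell_{\bar Q}(w)\ell_{\bar Q}(w')=0 . \]

For the last assertion, (\ref{Eq:Root}) shows that the forms $\ell_Q$ for $Q\in N^-$ are coordinates on $L(D)$.
In these coordinates, the linear system (\ref{Eq:Glue}) has the square matrix
$I-\mathrm{diag}(\zeta)\,T$, where $T$ does not depend on the parameters.
Its determinant is a polynomial in the parameters with constant term $1$.
It has degree at most one in each parameter allowed two values,
and degree at most two in each parameter allowed four values.
Hence it is non-zero for some allowed choice.
\end{proof}

\section{Construction of the representations}
\label{Sec:Main}

By Proposition \ref{Prop:Necessary}, only the existence statements of Theorem \ref{Thm:Main} remain to be proved.
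We pass from a theta characteristic to a matrix by means of a trace form,
as is done for definite representations in \cite{Hanselka} (see also the explicit formulas in \cite[\S4]{HV}).

\subsection{Real symmetric nets}
\label{Sub:Symmetric}

\begin{proof}[Proof of Theorem \ref{Thm:Main} (1)]
We use the data of Section \ref{Sec:Nodes}, with parameters as in the last assertion of Proposition \ref{Prop:Glue}.
Choose real coordinates such that $F$ does not vanish at $e:=(1,0,0)$ and the line $x_1=0$ misses $\varphi(N)$.
Put
\[ t:=x_2/x_1,\qquad u:=x_0/x_1 . \]
Changing the sign of $x_2$ if necessary, we may assume that $(t,u)$ is a positively oriented chart
on the hemisphere $x_1>0$ of $S$.
On $Y$, the function $t$ defines a finite morphism $Y\to\PP^1$ of degree $n$.
Let $B$ be its polar divisor. Then $u\in L(B)$, and $B$ is disjoint from $N$.

Call $t_0\in\R$ \emph{general} if the line $x_2=t_0x_1$ meets $C_{\mathrm{red}}$ transversally at smooth points,
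and the fiber $\Phi:=t^{-1}(t_0)\subset Y(\C)$ avoids $N$ and the support of $D$.
All but finitely many $t_0$ are general.
For these, $\Phi$ consists of $n$ points, and $\eta/dt$ is finite and non-zero at each of them.

\smallskip
\noindent\emph{Step 1: the space on which the net acts.}
Let $W\subset L(D+B)$ be the subspace defined by (\ref{Eq:Glue}).
By (\ref{Eq:Root}) and Riemann--Roch, $\dim L(D+B)\geq\#N^-+n$. Hence $\dim W\geq n$.
Let $t_0$ be general.
If $w\in W$ vanishes on $\Phi$, then $w/(t-t_0)$ lies in $L(D)$.
It satisfies (\ref{Eq:Glue}), because $t$ takes the same value at the two points of each pair.
So it is zero. Therefore evaluation is an isomorphism
\begin{equation}
\label{Eq:Eval}
W\overset{\sim}{\longrightarrow}\C^{\Phi}.
\end{equation}
By Proposition \ref{Prop:Glue} (1), $W$ is stable under conjugation.
Its real part $W_\R$ has dimension $n$, and (\ref{Eq:Eval}) identifies it with
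$\{(z_y)\mid z_{\bar y}=\overline{z_y}\}$.

\smallskip
\noindent\emph{Step 2: the net.}
Let $\Tr$ be the trace of differentials along $t\colon Y\to\PP^1$.
For $w,w'\in W$, the poles of $ww'\eta$ are bounded by $N+2B$, and those of $uww'\eta$ by $N+3B$.
The two points of a pair have the same values of $t$ and of $u$.
By Proposition \ref{Prop:Glue} (2), the residues of either differential cancel in the trace.
So the two traces are holomorphic on the affine line, with poles of order at most two and three at infinity.
We can therefore write
\[ \Tr(ww'\eta)=\beta_0(w,w')\,dt,\qquad\Tr(uww'\eta)=\big(\beta_1(w,w')+t\,\beta_2(w,w')\big)\,dt . \]
The $\beta_i$ are symmetric bilinear forms on $W$, and they are real on $W_\R$.
In a basis of $W_\R$, we get a real symmetric net
\[ M:=x_0\beta_0-x_1\beta_1-x_2\beta_2 \]
of size $n$. For general $t_0$ and any $u_0$, the definition of the trace gives
\begin{equation}
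\label{Eq:Diagonal}
M(u_0,1,t_0)(w,w')=\sum_{y\in\Phi}\big(u_0-u(y)\big)\,\frac{\eta}{dt}(y)\,w(y)\,w'(y).
\end{equation}

\smallskip
\noindent\emph{Step 3: the determinant.}
By (\ref{Eq:Eval}) and (\ref{Eq:Diagonal}), the form $\beta_0$ is non-degenerate, and
\[ \det M(u_0,1,t_0)=\det\beta_0\cdot\prod_{y\in\Phi}\big(u_0-u(y)\big)=\frac{\det\beta_0}{F(e)}\,F(u_0,1,t_0). \]
Hence $\det M=cF$ for some $c\in\R^\times$.

\smallskip
\noindent\emph{Step 4: the index.}
Let $t_0$ be general, and let $u_0$ be real with $F(u_0,1,t_0)\neq0$.
On $W_\R$, a pair of conjugate points of $\Phi$ contributes to (\ref{Eq:Diagonal})
a form $z\mapsto\mathrm{Re}(az^2)$ on $\C$ with $a\neq0$. This form has signature zero.
For a real point $y\in\Phi$, let $\varepsilon(y)$ be the sign of $(\eta/dt)(y)$.
It is $+1$ exactly when $t$ increases along the oriented curve $Y(\R)$ at $y$. We obtain
\begin{equation}
\label{Eq:Signature}
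n-2\ind M(u_0,1,t_0)=\sum_{y\in\Phi\cap Y(\R)}\varepsilon(y)\,\sgn\big(u_0-u(y)\big).
\end{equation}

We compare this with $n-2\iota(u_0,1,t_0)$, as a function of $u_0$.
When $u_0$ increases through a point of an arc $a$, oriented so that $t$ increases,
we pass from the right side of $a$ to its left side.
So $n-2\iota$ increases by $2j(a)$.
By the construction in Subsection \ref{Sub:Orientation}, $j(a)$ is the sum of the $\varepsilon(y)$ over that point.
Thus $n-2\iota(u_0,1,t_0)$ has the same jumps as (\ref{Eq:Signature}).
Its limits as $u_0\to\pm\infty$ are $n-2\iota(\pm e)$, which are opposite by (b).
The limits of (\ref{Eq:Signature}) are opposite as well. Hence the two functions coincide.

We have shown that $\ind M=\iota$ on a dense subset of the hemisphere $x_1>0$.
By (b) and local constancy, the equality holds on all of $S\setminus Z$.
Condition (a) now gives $c>0$, and $c^{-1/n}M$ is the required net.
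\end{proof}

\subsection{Hermitian nets}

\begin{proof}[Proof of Theorem \ref{Thm:Main} (2)]
By part (1), we may assume that $F$ is exceptional. Then $Y(\R)=\emptyset$.
Let $\eta$ be a real differential, non-zero on each component.
We can write $\dv\eta=E+\bar E$ with $E$ as in Corollary \ref{Cor:Twist}.
On a geometrically connected component, any such decomposition has the right degree.
On any other component, split the part of $\dv\eta$ on one of the two Riemann surfaces as $E_1+E_2$
with $\deg E_1=\deg E_2$, and take $E_1+\bar E_2$.

Every element of $H^-$ is the class of a divisor $\Gamma-\bar\Gamma$.
By Corollary \ref{Cor:Twist}, there is $D=E+\Gamma-\bar\Gamma$ with $L(D)=0$, and we have $D+\bar D=\dv\eta$.
Repeat Steps 1--3 above with $N=\emptyset$ and $W=L(D+B)$, using $w\overline{w'}$ in place of $ww'$,
and letting general fibers avoid $\bar D$ as well as $D$.
The forms $\beta_i$ are now Hermitian,
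and (\ref{Eq:Diagonal}) holds with $\overline{w'(\bar y)}$ in place of $w'(y)$.
We get a Hermitian net $M$ with $\det M=cF$ and $c\in\R^\times$.
Since $Z=\emptyset$, both $\ind M$ and $\iota$ are constant, hence equal to $n/2$ by (b).
So $c>0$ by (a), and we rescale $M$.
\end{proof}

\section{Applications}
\label{Sec:Applications}

\subsection{Existence of representations}
\label{Sub:Existence}

A chamber $\Omega$ is \emph{symmetric} if $\Omega=-\Omega$.
For odd $n$ there is none, because $F(-x)=-F(x)$.

\begin{prop}
\label{Prop:Sign}
A non-zero real ternary form $F$ of degree $n\geq 1$ is the determinant of a real symmetric net of size $n$
if and only if it is not exceptional and $(-1)^{n/2}F>0$ on every symmetric chamber.
\end{prop}

\begin{proof}
On a symmetric chamber, an index function equals $n/2$ by (b). This gives the necessity.
For the converse, it is enough by Theorem \ref{Thm:Main} to construct an index function.

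If $n$ is odd, let $\iota$ be whichever of $(n\pm1)/2$ satisfies (a).
If $n$ is even, put $\iota=n/2$ on the chambers where $(-1)^{n/2}F>0$.
The other chambers form pairs $\{\Omega,-\Omega\}$ with $\Omega\neq-\Omega$.
Put $\iota=n/2+1$ on one member of each pair, and $\iota=n/2-1$ on the other.
In both cases (a) and (b) hold.
The function jumps by $1$ at wall points of odd multiplicity, and by at most $2$ at the others. So (c) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Dixon}]
The image of a symmetric chamber in $\PP^2(\R)$ contains a non-contractible loop, and any two such loops meet.
So there is at most one symmetric chamber, and $F$ or $-F$ satisfies the sign condition of Proposition \ref{Prop:Sign}.
Finally, a curve of odd degree has a real point.
Hence $F$ is not exceptional exactly when $C(\R)\neq\emptyset$ or $4\mid n$.
\end{proof}

\begin{cor}
\label{Cor:Affine}
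Let $f\in\R[x_1,x_2]$ have degree $n\geq1$, and let $F$ be its homogenization.
The least size of a real symmetric matrix of affine linear forms with determinant $f$
is $n$ if $F$ satisfies the conditions of Proposition \ref{Prop:Sign}, and $n+1$ otherwise.
\end{cor}

\begin{proof}
The size is at least $n$, and Proposition \ref{Prop:Sign} decides whether $n$ is possible.
The form $x_0F$ has real zeros.
It has no symmetric chamber, since every path from $x$ to $-x$ meets $x_0=0$.
So it is the determinant of a real symmetric net of size $n+1$.
\end{proof}

\subsection{The signature at a point}
\label{Sub:Signature}

\begin{proof}[Proof of Corollary \ref{Cor:Signature}]
The function $d$ is a metric on the set of chambers, invariant under the antipodal map,
and $(-1)^{d(x,y)}F(x)F(y)>0$.
Condition (c) is equivalent to $|\iota(x)-\iota(y)|\leq d(x,y)$ for all $x,y$.
The necessity follows from (a), (b) and this inequality for $(x,y)=(e,-e)$.

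For the converse, put
\begin{align*}
\iota_-(x)&:=\max\{\,q-d(e,x),\ n-q-d(-e,x)\,\},\\
\iota_+(x)&:=\min\{\,q+d(e,x),\ n-q+d(-e,x)\,\}.
\end{align*}
Both functions satisfy (a) and (c), and $\iota_+(x)+\iota_-(-x)=n$.
The inequality $|n-2q|\leq d(e,-e)$ gives $\iota_\pm(e)=q$.
By assumption, $F$ has an index function $\iota_0$ and is not exceptional.
Let $\iota(x)$ be the median of $\iota_-(x)$, $\iota_0(x)$ and $\iota_+(x)$.
Then $\iota$ satisfies (a), (b) and (c), and $\iota(e)=q$. Apply Theorem \ref{Thm:Main}.
\end{proof}

\subsection{Other base fields}

Lemma \ref{Lem:Isotropic} also gives a criterion in terms of the mod $2$ Galois representation studied in \cite{II}.

\begin{prop}
\label{Prop:Fields}
Let $K$ be a field of characteristic different from two.
Consider smooth projective geometrically connected curves $Y$ over $K$ with $Y(K)\neq\emptyset$.
\begin{enumerate}
\item If the Galois group of $K$ acts on $\Jac(Y)[2]$ through a group of order at most two,
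then $Y$ has a non-effective theta characteristic over $K$.
\item Every such curve $Y$ has a non-effective theta characteristic over $K$
if and only if $K$ is separably closed or real closed.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\sigma$ generate the image, and put $V:=\Jac(Y)[2](\overline K)$.
Since $\sigma^2=1$, we have $\im(1+\sigma)\subset V^\sigma=\im(1+\sigma)^\perp$.
A maximal isotropic subgroup $H$ containing $\im(1+\sigma)$ therefore lies in $V^\sigma$.

Theta characteristics correspond, Galois equivariantly, to the quadratic forms on $V$
whose polar form is the Weil pairing (\cite{MumfordTheta}, \cite[\S6.2]{II}).
Let $Q$ be one of these forms.
The linear form $Q\circ\sigma+Q$ vanishes on $V^\sigma$, so it equals $\langle\,\cdot\,,(1+\sigma)v\rangle$ for some $v$.
Then $Q+\langle\,\cdot\,,v\rangle$ is fixed by $\sigma$.
By Lemma \ref{Lem:Isotropic}, some twist of the corresponding theta characteristic by an element of $H$ is non-effective.
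Its class is Galois invariant, and it descends to $K$ because $Y(K)\neq\emptyset$.

(2) One implication follows from (1).
If $K$ is neither separably closed nor real closed, then by the Artin--Schreier theorem
there is a separable irreducible polynomial $f\in K[x]$ of degree $r\geq3$.
Let $Y$ be the curve $y^2=f(x)$ if $r$ is odd, and $y^2=xf(x)$ if $r$ is even.
Let $g$ be its genus.
Its non-effective theta characteristics correspond to the partitions of the $2g+2$ branch points
into two sets of size $g+1$ \cite[IIIa, Proposition 6.1]{MumfordTata}.
The branch point $\infty$ is rational, so both parts of an invariant partition are Galois stable.
But the roots of $f$ form an orbit of size $r>g+1$. Hence no such partition is invariant.
\end{proof}

\subsection{Concluding remarks}

\begin{rem}
Theorem \ref{Thm:Main} cannot be proved one irreducible factor at a time. For example,
\[
\det\begin{pmatrix}0&x_2&x_1\\x_2&0&x_0\\x_1&x_0&0\end{pmatrix}=2x_0x_1x_2 .
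\]
This net has trace zero, so it is nowhere definite,
whereas a diagonal net with the same determinant is definite on two chambers.
It comes from three pairs of type (I). Similarly,
\[
\det\begin{pmatrix}x_2&0&-x_1&x_0\\0&x_2&x_0&x_1\\-x_1&x_0&-x_2&0\\x_0&x_1&0&0\end{pmatrix}
=(x_0^2+x_1^2)(x_0^2+x_1^2+x_2^2),
\]
although the second factor is exceptional.
This is the last case in the proof of Lemma \ref{Lem:Nodes}.
\end{rem}

\begin{prob}
The curves used in the proof of Proposition \ref{Prop:Fields} (2) are hyperelliptic.
Let $K$ be a field which is neither algebraically closed nor real closed.
Is there always a plane curve over $K$ with a $K$-rational point and without a symmetric determinantal representation?
\end{prob}

\end{document}
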